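\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\parag}[1]{\par\vspace{2mm}\noindent{\bf #1} }
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\Tr}{Tr}

\title{The Babai--S\'os problem on Sidon sets in abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A subset $S$ of an abelian group is called a \emph{Sidon set} if the equation $a+b=c+d$ has no solution in $S$ that involves three or more distinct elements. How large a Sidon set must an abelian group of order $n$ contain? In 1985, Babai and S\'os showed that the answer is at least a constant times $n^{1/3}$. We raise the exponent to $\frac7{20}-o(1)$ for all abelian groups, and to $\frac{\log 3}{\log 15}-o(1)=0.4056\ldots-o(1)$ for those of odd order.
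\end{abstract}

\maketitle

\section{Introduction}

Following Babai and S\'os~\cite{BS}, we call a subset $S$ of an abelian group $G$ a \emph{Sidon set} if every solution of $a+b=c+d$ in $S$ involves at most two distinct elements. We call $S$ a \emph{strict} Sidon set if every solution satisfies $\{a,b\}=\{c,d\}$. The only difference is that the first definition tolerates $2a=2c$, so the two notions agree in $\Z$ and in groups of odd order. For a finite subset $X$ of an abelian group, let $s(X)$ denote the largest size of a Sidon set contained in $X$.

If $G$ has order $n$, then counting sums gives $s(G)\le\sqrt{2n}+1$. For cyclic groups, this is the right order of magnitude, by the constructions of Singer~\cite{Singer} and of Erd\H os and Tur\'an~\cite{ET}. The same is true for the groups $\Z_p^{2j}$ with $p$ prime, $\Z_4^j$, $\F_q\times\F_q^\times$, and a few other families; see \cite{Lindstrom, BS, Ruzsa93} and the account of Eberhard and Manners~\cite{EM}. Each of these groups is closely tied to a finite field.
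\smallskip

What can be said about an \emph{arbitrary} abelian group of order $n$? Babai and S\'os~\cite[Theorem 4.2]{BS} proved by a probabilistic argument that
\begin{equation}\label{eq:BS}
s(G)\ge cn^{1/3}
\end{equation}
for an absolute constant $c>0$, whose value was later improved by Godsil and Imrich~\cite{GI}. Babai conjectured that $s(G)\ge cn^{1/2}$ whenever $n$ is odd (see \cite[Conjecture C.29]{Bajnok}), and the question for general abelian groups also appears in Green's collection of open problems~\cite{Green}. Better bounds than \eqref{eq:BS} are known for special shapes of $G$. Babai and S\'os \cite[Proposition 5.3]{BS} obtained them for groups close to $\Z_p^j$, and Forey, Fres\'an, and Kowalski \cite[Section 4]{FFK} for groups close to $\Z_p^j\times\Z_m$ with $m\approx p^j$. The latter authors record \eqref{eq:BS} as the best general bound known. (For recent work on nonabelian groups, see~\cite{BT}.)
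\smallskip

The difficulty lies in groups with many small cyclic factors. Two examples show where the usual methods stop.
\begin{itemize}
\item Let $G=\Z_m^r$. Sums of two elements of the box $\{0,\ldots,\lceil m/2\rceil-1\}^r$ do not wrap around, so a Sidon set of integers can be copied into this box. This gives $s(G)\ge c\lceil m/2\rceil^{r/2}$, which is $n^{1/2-o(1)}$ as $m\to\infty$. However, the exponent of $n$ is only $0.306\ldots$ for $m=6$, and exactly $1/3$ for $m=8$. Passing to the subgroup $\Z_3^r$ or $\Z_4^r$, respectively, leads to the same two exponents.

\item Let $G=(\Z_4\times\Z_2)^r$. The subgroups $\Z_4^r$ and $\Z_2^{2r}$ have order $n^{2/3}$, so they again give the exponent $1/3$. Moreover, the elements of a strict Sidon set have distinct doubles, and $2G=\{2x:x\in G\}$ has just $n^{1/3}$ elements. Hence, no construction of strict Sidon sets can do better here.
\end{itemize}

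We show that, nevertheless, the exponent in \eqref{eq:BS} can be increased for all abelian groups at once.

\begin{theorem}\label{main}
Every abelian group $G$ of order $n\ge2$ satisfies $s(G)\gtrsim n^{7/20}$.
\end{theorem}

Here $A\gtrsim B$ means that $A\ge cB/\log n$ for an absolute constant $c>0$. All logarithms are to base $2$. The proof transfers algebraic Sidon sets into $G$ along Freiman homomorphisms. Section~2 contains the tools and an outline, and Section~3 the proof itself.

The motivation in \cite{BS} was that if $s(G)\ge k$, then every graph on $k$ vertices is an induced subgraph of some Cayley graph of $G$ \cite[Proposition 3.1]{BS}. By Theorem~\ref{main}, this holds for every abelian group of order at least $k^{20/7+o(1)}$, whereas \eqref{eq:BS} requires order at least a constant times $k^3$.
\smallskip

In the setting of Babai's conjecture, we obtain a considerably larger exponent. The argument also has a version for strict Sidon sets.

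\begin{theorem}\label{second}
Let $G$ be an abelian group of order $n\ge2$.
\begin{enumerate}[(i)]
\item If $n$ is odd, then $s(G)\gtrsim n^{\theta}$, where $\theta=\frac{\log3}{\log15}=0.4056\ldots$.
\item For every $n$, the group $G$ contains a strict Sidon set of size $\gtrsim\min\{|2G|,\,n^{7/20}\}$.
\end{enumerate}
\end{theorem}

Whenever $|2G|\le n^{7/20}$, the bound in (ii) is optimal up to the logarithmic factor. We do not reach the exponent $1/2$, and Babai's conjecture remains open. In particular, we do not know whether $s(\Z_{15}^r)=15^{(1/2-o(1))r}$.

\section{Freiman maps, algebraic Sidon sets, proof idea}

We need one way of moving Sidon sets between groups and two sources of Sidon sets. Much of this material is classical, but we give proofs of the precise versions that will be used.

\parag{Freiman maps.}
Let $X$ and $Y$ be finite nonempty subsets of two abelian groups. We write $X\preceq Y$ if there is a map $\psi:X\to Y$ such that, for all $a,b,c,d\in X$,
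\[
\psi(a)+\psi(b)=\psi(c)+\psi(d)\quad\Longrightarrow\quad a+b=c+d.
\]
Taking $b=d$, we see that $\psi$ is injective. Its inverse is a Freiman homomorphism in the sense of \cite[Chapter 5]{TV}. The image under $\psi$ of a Sidon set is a Sidon set, and likewise for strict Sidon sets. In particular, $X\preceq Y$ implies $s(X)\le s(Y)$. The relation $\preceq$ is transitive, it is preserved by direct products, and it holds whenever $X\subseteq Y$.

For a positive integer $L$, put $[L]=\{0,1,\ldots,L-1\}\subset\Z$. The following rules are versions of the familiar device of avoiding carries, which is also used in \cite{BS} and \cite{FFK}.

\begin{prop}\label{rules}
For positive integers $d,m,m_i,K,L$, the following hold.
\begin{enumerate}[(a)]
\item $\Z_d\times\big[\lceil\frac m{2d}\rceil\big]\preceq\Z_m$ whenever $d$ divides $m$.
\item $[KL]\preceq[K]\times[L]$.
\item $\Z_m\preceq[m]$. Also, $\Z_{m_1}\times\dots\times\Z_{m_k}\preceq[L]$ whenever $L\ge\prod_i(2m_i-1)$.
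\end{enumerate}
\end{prop}

\begin{proof}
For (a), let $\psi(x,y)=\frac md x+y$, and suppose that the images of four points $(x_i,y_i)$ satisfy the Sidon equation. Then the integer $y_1+y_2-y_3-y_4$ is divisible by $m/d$. Its absolute value is at most $2\lceil\frac m{2d}\rceil-2<m/d$, so it is zero. It follows that $x_1+x_2=x_3+x_4$ in $\Z_d$.

For (b), let $\psi(x+Ky)=(x,y)$, where $x\in[K]$ and $y\in[L]$.

For the first part of (c), send each residue to its representative in $[m]$. For the second, choose representatives $x_i\in[m_i]$ and let
\[
\psi(x_1,\ldots,x_k)=\sum_i x_i\prod_{j<i}(2m_j-1).
\]
No carry occurs when two such numbers are added, so their sum determines the sum in each coordinate.
\end{proof}

\parag{Irreducible polynomials.}
Unique factorization has long been used to produce Sidon sets; see \cite{BC, Ruzsa98, Cilleruelo} and \cite[Section 6]{EM}. We apply it modulo a polynomial with repeated factors. The resulting groups of units are instances of the generalized Jacobians considered in~\cite{FFK}. What matters for us is that the degrees of the factors can be chosen freely.

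Fix a prime $p$. For $e\ge1$, let $U_e$ be the multiplicative group of those elements of $\F_p[t]/(t^e)$ whose constant term is $1$. It has order $p^{e-1}$. If $g\in\F_p[t]$ is irreducible of degree $d$, then
\begin{equation}\label{eq:units}
\big(\F_p[t]/(g^e)\big)^\times\cong\Z_{p^d-1}\times U_e^{\,d}.
\end{equation}
Indeed, the residues congruent to $1$ modulo $g$ form the Sylow $p$-subgroup, and the quotient by it is $\F_{p^d}^\times$. Since $(1+h)^{p^i}=1+h^{p^i}$, the equation $x^{p^i}=1$ has exactly $p^{d(e-\lceil e/p^i\rceil)}$ solutions in this subgroup. These numbers determine a finite abelian $p$-group, and they are the $d$th powers of the corresponding numbers for $U_e$. The same count shows that $U_p\cong\Z_p^{p-1}$ and that, for $p=2$,
\begin{equation}\label{eq:U}
U_2\cong\Z_2,\qquad U_3\cong\Z_4,\qquad U_4\cong\Z_4\times\Z_2,\qquad U_5\cong\Z_8\times\Z_2.
\end{equation}

\begin{prop}\label{poly}
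Let $p$ be a prime, let $d_2,\ldots,d_E\ge0$ be integers, and let $L\ge p^{d_2+\dots+d_E}$ be an integer. Then
\[
X=U_2^{d_2}\times\dots\times U_E^{d_E}\times[L]
\]
contains a strict Sidon set of size at least $c|X|^{1/2}/\log(2|X|)$, where $c>0$ depends only on $p$ and $E$.
\end{prop}

\begin{proof}
Define the integer $d_1\ge0$ by $p^{d_1+\dots+d_E}\le L<p^{d_1+\dots+d_E+1}$. For $e=1,\ldots,E$ in turn, choose $d_e'$ as follows. If $d_e\le E$, put $d_e'=0$. Otherwise, let $d_e'$ be one of the numbers $d_e-E,\ldots,d_e-1$ that has not been chosen before. Let $J=\{e:d_e'>0\}$. For $e\in J$, pick a monic irreducible polynomial $g_e$ of degree $d_e'$, and set $f=\prod_{e\in J}g_e^e$.

We have $|X|<p^{1+\sum_e ed_e}$ and $d_e'\ge d_e-E$, so $p^{\deg f}\ge c_1|X|$ for some $c_1=c_1(p,E)>0$. A single point is a strict Sidon set, so we may assume that $|X|$, and hence $\deg f$, is large in terms of $p$ and $E$.

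The polynomials $g_e$ are distinct. By \eqref{eq:units} and the Chinese Remainder Theorem,
\[
R:=\big(\F_p[t]/(f)\big)^\times\cong\prod_{e\in J}U_e^{d_e'}\times\prod_{e\in J}\Z_{p^{d_e'}-1}.
\]
The group $U_1$ is trivial and $\prod_{e\in J}2p^{d_e'}\le\prod_{e\in J}p^{d_e}\le L$. Therefore, Proposition~\ref{rules}(c) gives $R\preceq X$.

Put $k=\lfloor\frac12\deg f\rfloor$. There are at least $p^k/(2k)$ monic irreducible polynomials of degree $k$, and at most $E$ of them divide $f$. The others represent distinct elements of $R$. Suppose that four of them satisfy $P_1P_2\equiv P_3P_4\pmod f$. Both products are monic, so their difference has degree less than $2k\le\deg f$ and must vanish. By unique factorization, $\{P_1,P_2\}=\{P_3,P_4\}$. Thus, $R$ contains a strict Sidon set of size at least $p^k/(2k)-E$, and so does $X$.
\end{proof}

\parag{Parabolas.}
Proposition~\ref{poly} requires the interval $[L]$ to be sufficiently long. When it is not, we use the next statement. Part (i) is classical \cite{ET, Lindstrom, BS}; for $q=4$, see \cite[Section 3]{EM}. Part (ii) deals with the second example of the Introduction.

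\begin{prop}\label{parabola}
Let $j\ge0$ be an integer.
\begin{enumerate}[(i)]
\item If $q$ is a prime or $q=4$, then $s(\Z_q^j)\ge q^{(j-1)/2}$.
\item $s\big((\Z_4\times\Z_2)^j\big)\ge2^{5\lfloor j/4\rfloor}$.
\end{enumerate}
\end{prop}

\begin{proof}
If $q$ is an odd prime, then the parabola $\{(x,x^2):x\in\F_{q^k}\}$ is a Sidon set in $\Z_q^{2k}$, because $x+y$ and $x^2+y^2$ determine $\{x,y\}$. This proves (i) for odd $q$.

For the remaining cases, let $V$ and $W$ be finite vector spaces over $\F_2$, and let $\beta:V\times V\to W$ be a symmetric bilinear map. The operation
\[
(x,\xi)+(y,\eta)=(x+y,\ \xi+\eta+\beta(x,y))
\]
makes $V\times W$ an abelian group $H$, in which $2(x,\xi)=(0,\beta(x,x))$. Hence, $H\cong\Z_4^i\times\Z_2^{i'}$, where $2^i$ is the number of values taken by $\beta(x,x)$.

Let $X\subseteq V$, and suppose that $X\times\{0\}$ is not a Sidon set in $H$. Then $x+y=z+w$ and $\beta(x,y)=\beta(z,w)$ for some $x,y,z,w\in X$, at least three of which are distinct. In fact, all four are distinct: if two of them coincide, then so do the other two. Thus, $u=x+z$ and $v=y+z$ are distinct and nonzero, and
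\begin{equation}\label{eq:zero}
\beta(u,v)=\beta(x,y)+\beta(z,x+y+z)=\beta(x,y)+\beta(z,w)=0.
\end{equation}

Take $X=V=W=\F_{2^k}$. If $\beta(u,v)=uv(u+v)$, then $H\cong\Z_2^{2k}$, and if $\beta(u,v)=uv$, then $H\cong\Z_4^k$. In both cases, \eqref{eq:zero} is impossible, so $s(H)\ge2^k$. This completes the proof of (i).

For (ii), we may assume that $j=4k$ with $k\ge1$. Put $Q=2^{2k}$, $V=\F_{Q^3}$, and $W=(V/\F_Q)\times\F_Q$, where $V/\F_Q$ is the additive quotient. Define
\[
\beta(u,v)=\big(uv+\F_Q,\ \Tr(u^Qv+uv^Q)\big),
\]
where $\Tr$ is the trace from $\F_{Q^3}$ to $\F_Q$. Then $\beta(x,x)=(x^2+\F_Q,0)$ takes $Q^2=2^{4k}$ values and $|H|=2^{12k}$, so $H\cong(\Z_4\times\Z_2)^{4k}$.

Suppose that $\beta(u,v)=0$ with $u,v\ne0$. The first coordinate shows that $v=\lambda/u$ for some $\lambda\in\F_Q^\times$. Write $u_1=u$, $u_2=u^Q$, $u_3=u^{Q^2}$. Since the characteristic is $2$, the second coordinate equals
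\[
\lambda\sum_{i\ne i'}\frac{u_i}{u_{i'}}=\lambda\,\frac{(u_1+u_2)(u_2+u_3)(u_3+u_1)}{u_1u_2u_3}.
\]
It vanishes only if two of the $u_i$ coincide, that is, only if $u\in\F_Q$. In that case, $v\in\F_Q$ as well.

By (i), the additive group $\F_Q\cong\Z_2^{2k}$ contains a Sidon set $T$ of size $2^k$. Let $X\subset V$ consist of one translate of $T$ in each coset of $\F_Q$. By the previous paragraph, \eqref{eq:zero} would put the four distinct elements $x,y,z,w$ in one coset, and hence in one translate of $T$. This contradicts $x+y=z+w$. Therefore, $s(H)\ge|X|=Q^22^k=2^{5k}$.
\end{proof}

\parag{Proof idea.}
Write $G$ as a product of cyclic groups $\Z_m$. Replacing $\Z_m$ by an interval discards about half of its elements, which is too expensive for small $m$. Proposition~\ref{rules}(a) allows us to keep a subgroup intact and to cut only the quotient. For instance, $\Z_{15}$ yields an interval with $8$ points, but it also yields $\Z_3\times[3]$, which has $9$. Doing this in every factor, we obtain the product of a $p$-group and one long interval. Proposition~\ref{poly} finds a Sidon set of nearly square root size in such a product.

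For odd $n$, this is the whole proof. In general, the factors $\Z_2$, $\Z_3$, and $\Z_5$ need additional care. If they occur, we also move all of $G$ to one of the groups in Proposition~\ref{parabola}. The logarithm of each of the resulting bounds is a sum over the cyclic factors. So it suffices to find a weighted average of the bounds that is large enough on every single factor.

\section{Proof of Theorem~\ref{main}}

Put $\sigma(G)=2\log s(G)$, and let $\Delta$ stand for a quantity of the form $2\log\log n+O(1)$. All implied constants are absolute. We have to show that
\begin{equation}\label{eq:goal}
\sigma(G)\ge0.7\log n-\Delta.
\end{equation}
Write $G=\Z_{m_1}\times\dots\times\Z_{m_r}$, where $m_1\ge2$ and $m_1\mid m_2\mid\dots\mid m_r$. We start with two general lower bounds.
\smallskip

Take $p=2$ in the definition of $U_e$. Call a set \emph{good} if it has the form
\[
U_2^{d_2}\times U_3^{d_3}\times U_4^{d_4}\times U_5^{d_5}\times[L]\qquad\text{with}\quad L\ge2^{d_2+d_3+d_4+d_5}.
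\]
Let $g(Y)$ be the maximum of $\log|X|$ over all good sets $X\preceq Y$. By Proposition~\ref{rules}(b), we have $g(Y\times Y')\ge g(Y)+g(Y')$, and by Proposition~\ref{poly},
\begin{equation}\label{eq:good}
\sigma(G)\ge g(G)-\Delta.
\end{equation}
Proposition~\ref{rules}(a) and \eqref{eq:U} provide the good sets $\big[\lceil m/2\rceil\big]\preceq\Z_m$ and
\begin{align*}
U_3\times[2]&\preceq\Z_4^2, & U_2\times[2]&\preceq\Z_6,\\
U_5\times[2]&\preceq\Z_8^2, & U_2\times[3]&\preceq\Z_{10}.
\end{align*}
Accordingly, define
\[
w(4)=\tfrac32,\qquad w(6)=2,\qquad w(8)=\tfrac52,\qquad w(10)=\log6,
\]
and $w(m)=\log\lceil m/2\rceil$ for all other $m\ge2$. Pairing up the factors $\Z_4$, and also the factors $\Z_8$, we leave out at most one of each. Hence, for any set of indices $I$,
\begin{equation}\label{eq:w}
g\Big(\prod_{i\in I}\Z_{m_i}\Big)\ge\sum_{i\in I}w(m_i)-4.
\end{equation}
Note that
\begin{equation}\label{eq:wbig}
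w(m)\ge0.7\log m\qquad\text{for all }m\notin\{2,3,5\}.
\end{equation}
For $m\ge11$, this follows from $m/2\ge m^{0.7}$. The values $m=4,6,7,8,9,10$ are checked directly.

For the second bound, let $q\in\{2,3,4,5\}$. For every multiple $m$ of $q$, put
\[
v_q(m)=\log q+\gamma_q\log\Big\lceil\frac m{2q}\Big\rceil,\qquad\text{where}\quad\gamma_q=\frac{\log q}{\log(2q-1)}.
\]
We have $\gamma_2>\frac58$, $\gamma_4>\frac7{10}$, and $\gamma_3,\gamma_5>\frac23$. Suppose that $q\mid m_i$ for all $i\in I$, and let $L=\prod_{i\in I}\lceil\frac{m_i}{2q}\rceil$. Parts (a) and (b) of Proposition~\ref{rules} give $\Z_q^{|I|}\times[L]\preceq\prod_{i\in I}\Z_{m_i}$, and part (c) gives $\Z_q^k\preceq[L]$ whenever $(2q-1)^k\le L$. Thus,
\begin{equation}\label{eq:v}
\Z_q^{\lfloor j\rfloor}\preceq\prod_{i\in I}\Z_{m_i},\qquad\text{where}\quad j=\frac1{\log q}\sum_{i\in I}v_q(m_i).
\end{equation}

There are three cases, according to the value of $m_1$.

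\parag{Case 1: $m_1\notin\{2,3,5\}$.}
Since $m_1$ divides every $m_i$, none of the $m_i$ belongs to $\{2,3,5\}$. Then \eqref{eq:goal} follows from \eqref{eq:good}, \eqref{eq:w}, and \eqref{eq:wbig}.

\parag{Case 2: $m_1=q\in\{3,5\}$.}
By \eqref{eq:good} and \eqref{eq:w}, we have $\sigma(G)\ge\sum_iw(m_i)-\Delta$. By \eqref{eq:v} and Proposition~\ref{parabola}(i), we also have $\sigma(G)\ge\sum_iv_q(m_i)-O(1)$. Average these bounds with weights $\frac45$ and $\frac15$. It remains to check that, for every multiple $m$ of $q$,
\begin{equation}\label{eq:case2}
\tfrac45w(m)+\tfrac15v_q(m)\ge0.7\log m.
\end{equation}
Let $\ell=\log m$. If $m\ge12$, then $w(m)\ge\ell-1$ and
\[
v_q(m)\ge\log q+\tfrac23(\ell-1-\log q)\ge\tfrac23(\ell-1)+\tfrac12.
\]
So the left-hand side of \eqref{eq:case2} is at least $\frac{14}{15}(\ell-1)+\frac1{10}$. This is at least $0.7\ell$, because $\ell\ge\log12>\frac{25}7$. The five remaining values of $m$ are covered by the following table.
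\[
\begin{array}{l|ccccc}
m&3&5&6&9&10\\ \hline
\text{left-hand side, rounded down}&1.116&1.732&1.916&2.311&2.532\\
\text{right-hand side, rounded up}&1.110&1.626&1.810&2.219&2.326
\end{array}
\]

\parag{Case 3: $m_1=2$.}
We change the notation and write
\[
G=\Z_2^a\times\Z_{m_1}\times\dots\times\Z_{m_r},
\]
where now $r\ge0$, all $m_i$ are even and at least $4$, and $m_1\mid\dots\mid m_r$. Put $\ell_i=\log m_i$, so that $\log n=a+\sum_i\ell_i$.

A good set can absorb some of the factors $\Z_2$. To count them, let $t(4)=\frac12$ and $t(m)=\log(m/2)$ for $m\ge6$, and put $t_k=t(m_1)+\dots+t(m_k)$. We claim that, for $0\le k\le r$,
\begin{equation}\label{eq:absorb}
g\Big(\Z_2^{\lfloor t_k\rfloor}\times\prod_{i\le k}\Z_{m_i}\Big)\ge\sum_{i\le k}2(\ell_i-1)-3.
\end{equation}
Indeed, suppose that $h$ of the numbers $m_1,\ldots,m_k$ are equal to $4$, and let $L$ be the product of $m_i/2$ over the others. Then $t_k=h/2+\log L$. Use the good set $U_4\times[2]\preceq\Z_2\times\Z_4^2$ for each of $\lfloor h/2\rfloor$ pairs of factors $\Z_4$. Use the good set $U_2^{\lfloor\log L\rfloor}\times[L]$ for the factors with $m_i\ge6$, together with $\lfloor\log L\rfloor$ copies of $\Z_2$. In total, we need at most $\lfloor t_k\rfloor$ copies of $\Z_2$, and the logarithms of the sizes add up to
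\[
4\lfloor h/2\rfloor+\lfloor\log L\rfloor+\log L\ge2h+2\log L-3.
\]
This proves \eqref{eq:absorb}.
\smallskip

\emph{Case 3a: $a<t_r$.} Choose $k$ with $t_{k-1}\le a<t_k$, and let $b=\lfloor a-t_{k-1}\rfloor$. Then $b<t(m_k)\le\log(m_k/2)$, so the set $U_2^b\times[m_k/2]\preceq\Z_2^b\times\Z_{m_k}$ is good. Also, $\lfloor t_{k-1}\rfloor+b\le a$. Applying \eqref{eq:absorb} to the factors before the $k$th and \eqref{eq:w} to those after it, we get
\[
g(G)\ge\sum_{i<k}2(\ell_i-1)+(b+\ell_k)+\sum_{i>k}w(m_i)-O(1).
\]
For every $i$, we have $2(\ell_i-1)\ge0.7(\ell_i+t(m_i))$. For $m_i=4$, this reads $2\ge1.75$, and for $m_i\ge6$, it is equivalent to $\ell_i\ge\frac{13}6$. Using also \eqref{eq:wbig} and $t_{k-1}+b>a-1$, we conclude that $g(G)\ge0.7\log n-O(1)$. Now \eqref{eq:good} yields \eqref{eq:goal}.
\smallskip

\emph{Case 3b: $a\ge t_r$.} Put $x_i=\ell_i-2\ge0$, so that
\begin{equation}\label{eq:target}
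0.7\log n=0.7a+\sum_i(1.4+0.7x_i).
\end{equation}
By \eqref{eq:good} and \eqref{eq:absorb} with $k=r$,
\begin{equation}\label{eq:A}
\sigma(G)\ge A-\Delta,\qquad\text{where}\quad A=\sum_i(2+2x_i).
\end{equation}

Next, let $v(8)=2$, and $v(m)=v_2(m)$ for $m\ne8$. For the factors $\Z_8$, use $\Z_2^2\preceq\Z_2\times[2]\preceq\Z_8$. For the other $\Z_{m_i}$, use \eqref{eq:v} with $q=2$. Then Proposition~\ref{parabola}(i) gives
\begin{equation}\label{eq:B}
\sigma(G)\ge B-O(1),\qquad\text{where}\quad B=a+\sum_iv(m_i).
\end{equation}
Observe that $v(m_i)\ge1+\frac58x_i$ for every $i$, and therefore
\[
0.3A+0.7B\ge0.7a+\sum_i(1.3+1.0375x_i).
\]
If no $m_i$ equals $4$, then every $x_i$ is at least $\log\frac32>\frac12$. In this case, the last expression is at least \eqref{eq:target}, and we are done.

We may therefore assume that $m_1=4$, so that all $m_i$ are divisible by $4$. Put $j=\frac12\sum_iv_4(m_i)$. By \eqref{eq:v}, we have $\Z_2^a\times\Z_4^{\lfloor j\rfloor}\preceq G$. The group on the left contains a copy of $(\Z_4\times\Z_2)^k$ whenever $k\le\lfloor j\rfloor$ and $2k\le a+\lfloor j\rfloor$. Hence, by Proposition~\ref{parabola}(ii),
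\begin{equation}\label{eq:C}
\sigma(G)\ge C-O(1),\qquad\text{where}\quad C=\tfrac54\min\{2j,\ a+j\}.
\end{equation}

If $a<j$, then, since $v_4(m_i)\ge2$,
\[
0.44A+0.56C=0.44A+0.7(a+j)\ge0.7a+\sum_i(1.58+0.88x_i),
\]
which is at least \eqref{eq:target}.

If $a\ge j$, then
\[
0.1A+0.7B+0.2C=0.7a+\sum_i\big(0.2+0.2x_i+0.7v(m_i)+0.25v_4(m_i)\big).
\]
We compare the $i$th summand with $1.4+0.7x_i$.
\begin{itemize}
\item For $m_i=4$, both are equal to $1.4$.
\item For $m_i=8$, they are $2.3$ and $2.1$, respectively.
\item For $m_i\ge12$, we use $v_4(m_i)\ge2+0.7(x_i-1)$ to see that the summand is at least $1.225+0.8125x_i$. This is at least $1.4+0.7x_i$, because $x_i\ge\log3>\frac{14}9$.
\end{itemize}
In either case, a weighted average of $A$, $B$, and $C$ is at least $0.7\log n$. Thus, \eqref{eq:goal} follows from \eqref{eq:A}, \eqref{eq:B}, and \eqref{eq:C}, and Theorem~\ref{main} is proved. \qed
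\bigskip

\parag{Changes needed for Theorem~\ref{second}.}
We begin with (ii). In Cases 1, 2, and 3a, we only used Sidon sets coming from Proposition~\ref{poly} or from groups of odd order. All of these are strict, so in these cases $G$ contains a strict Sidon set of size $\gtrsim n^{7/20}$. In Case 3b, the set behind \eqref{eq:A} comes from Proposition~\ref{poly}, so it is strict as well. Its size is $\gtrsim2^{A/2}=\prod_i(m_i/2)=|2G|$.
\smallskip

For (i), write $G=\Z_{m_1}\times\dots\times\Z_{m_r}$ with $m_1\ge3$ and $m_1\mid\dots\mid m_r$. Let $p$ be a prime divisor of $m_1$, and put $\alpha=2\theta=\frac{\log9}{\log15}=0.811\ldots$.

If $p>64$, then $m_i/2\ge m_i^{5/6}\ge m_i^\alpha$ for all $i$. By Proposition~\ref{rules}, we have $[L]\preceq G$ for some $L\ge n^\alpha$. The result follows from Proposition~\ref{poly}, applied with the prime $2$, $E=2$, and $d_2=0$.

Suppose now that $p<64$. Group the factors equal to $\Z_p$ into pairs, discarding at most one of them. We obtain a subgroup $G_1\times\dots\times G_h$ of index at most $p$, in which every $G_i$ is either cyclic or equal to $\Z_p^2$, and $|G_i|=pk_i$ for some odd $k_i\ge3$. In both cases, Proposition~\ref{rules}(a) gives $\Z_p\times[\frac{k_i+1}2]\preceq G_i$. Hence,
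\[
\Z_p^h\times[L]\preceq G,\qquad\text{where}\quad L=\prod_i\frac{k_i+1}2\ge2^h.
\]
Let $d=\lfloor h/(p-1)\rfloor$. Since $p\le2^{p-1}$, we have $p^d\le2^h\le L$. Thus, Proposition~\ref{poly}, with the prime $p$ and $E=p$, applies to $U_p^d\times[L]\cong\Z_p^{(p-1)d}\times[L]$. As $p$ is bounded, it gives
\[
s(G)\gtrsim(p^hL)^{1/2}=\prod_i\Big(\frac{p(k_i+1)}2\Big)^{1/2}.
\]

It remains to show that $p(k+1)/2\ge(pk)^\alpha$ for every odd $k\ge3$. Since $\alpha<1$, it is enough to consider $p=3$. The function $(k+1)k^{-\alpha}$ decreases up to $k=\alpha/(1-\alpha)=4.3\ldots$ and increases afterwards, so only $k=3$ and $k=5$ have to be checked. For $k=3$, we have $6>9^\alpha=5.94\ldots$. For $k=5$, we have $9=15^\alpha$ by the choice of $\alpha$. Therefore, $s(G)\gtrsim(n/p)^{\alpha/2}$, which proves (i). \qed

\end{document}
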